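# Low-lying eigenvalues determine a generic potential well

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H_\varepsilon=T_\varepsilon+V$, where $T_\varepsilon$ is either a translation invariant difference operator on $\ell^2((\varepsilon\mathbb Z)^d)$ or $-\varepsilon^2\Delta$ on $L^2(\mathbb R^d)$. We prove that the low-lying eigenvalues of $H_\varepsilon$, known modulo $O(\varepsilon^\infty)$, determine the Taylor series of $V$ at a well up to the symmetries of $T_\varepsilon$. We assume that the frequencies are rationally independent and that a finite jet of $V$ avoids an algebraic hypersurface. The dimension is arbitrary and $V$ need not have any symmetry. In particular, a generic real analytic potential is spectrally determined among real analytic potentials.

## 1. Introduction

This paper treats the inverse eigenvalue problem, in the limit $\varepsilon\to0$, for the operators
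$$H_\varepsilon=T_\varepsilon+V. \tag{1.1}$$
Here $V$ is a smooth potential on $\mathbb R^d$, and $T_\varepsilon$ is a difference operator on the lattice $(\varepsilon\mathbb Z)^d$ or the operator $-\varepsilon^2\Delta$.

To first order in $\varepsilon$, the low-lying eigenvalues of $H_\varepsilon$ see only the frequencies of the wells of $V$. This is the harmonic approximation, proved by Simon [Si] and Helffer–Sjöstrand [HS] for Schrödinger operators and by Klein–Rosenberger [KR1] for difference operators. The eigenvalues also have complete asymptotic expansions ([Si], [HS], [KR2]), which are computed from the Taylor series of $V$ at the wells. We show that, generically, this computation can be inverted.

For the Schrödinger operator, the expansions at a non-resonant well are equivalent to the quantum Birkhoff normal form (Sjöstrand [Sj], Guillemin–Paul–Uribe [GPU]). The Taylor series of $V$ has been recovered in the following cases:

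- $V$ is even in each variable (Guillemin–Uribe [GU]);
- $d=1$ and $V'''(0)\neq0$ (Colin de Verdière–Guillemin [CG], Hezari [He]);
- $V=f(x_1^2,\dots,x_d^2)+x_d^3\,g(x_1^2,\dots,x_d^2)$ with $g(0)\ne0$ (Hezari [He]).

Radial potentials are treated by Datchev–Hezari–Ventura [DHV], and [DH] is a survey. To our knowledge, all earlier results of this kind in dimension $d\geq2$ require a symmetry. The same restriction appears in Zelditch's theorem on analytic plane domains [Z]. Here we impose no symmetry on either of the two potentials being compared.

Our assumptions are as follows.

**Hypothesis 1.1.** (a) *One of the following holds.*

(L) *$T_\varepsilon$ acts on $\ell^2((\varepsilon\mathbb Z)^d)$ by*
$$T_\varepsilon u(x)=\sum_{\gamma\in\mathbb Z^d}c_\gamma\big(u(x)-u(x+\varepsilon\gamma)\big).$$
*The constants $c_\gamma=c_{-\gamma}\ge0$ decay faster than any power of $|\gamma|$, and $\{\gamma\mid c_\gamma>0\}$ generates $\mathbb Z^d$. We set $t(\xi)=\sum_\gamma c_\gamma(1-\cos\gamma\cdot\xi)$.*

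(S) *$T_\varepsilon=-\varepsilon^2\Delta$ acts on $L^2(\mathbb R^d)$. We set $t(\xi)=|\xi|^2$.*

(b) *$V\in C^\infty(\mathbb R^d,\mathbb R)$ is polynomially bounded and $\liminf_{|x|\to\infty}V(x)>\inf V$.*

The global minimizers of $V$ are called *wells*. At a non-degenerate well $x_0$, the *frequencies* $\omega_1,\dots,\omega_d$ are the positive square roots of the eigenvalues of $t''(0)V''(x_0)$. We call $V$ *non-resonant* if all its wells are non-degenerate and their frequencies, taken together, are linearly independent over $\mathbb Q$.

We write $E_k(\varepsilon)$ for the $k$-th min-max value of $H_\varepsilon$. For fixed $k$ and small $\varepsilon$ it is the $k$-th eigenvalue.

**Remark 1.2.** Let $\mathscr G$ be the group of all $A\in GL(d,\mathbb R)$ such that $t(A^T\xi)$ and $t(\xi)$ have the same Taylor series at $0$. In case (S), $\mathscr G=O(d)$. For the nearest neighbor Laplacian, $\mathscr G$ consists of the signed permutation matrices. By Appendix A, composing a non-resonant $V$ with a translation or an element of $\mathscr G$ changes each $E_k(\varepsilon)$ only by $O(\varepsilon^\infty)$.

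Our main theorem says that this is generically the only ambiguity.

**Theorem 1.3.** *Fix $d\geq1$ and $T_\varepsilon$ as in Hypothesis 1.1. There are an integer $n$ and a non-zero polynomial $Q$ with the following property.*

*Let $V$ and $\tilde V$ satisfy Hypothesis 1.1(b). Let $V$ be non-resonant, and let $x_0$ be a well of $V$ with*
$$Q\big((\partial^\alpha V(x_0))_{2\le|\alpha|\le n}\big)\neq0 .$$
*Assume that the min-max values $\tilde E_k(\varepsilon)$ of $T_\varepsilon+\tilde V$ satisfy*
$$\tilde E_k(\varepsilon)=E_k(\varepsilon)+O(\varepsilon^\infty)\qquad\text{for each fixed }k. \tag{1.2}$$
*Then there are a well $\tilde x_0$ of $\tilde V$ and a matrix $A\in\mathscr G$ such that*
$$\tilde V(\tilde x_0+x)=V(x_0+Ax)+O(|x|^\infty)\qquad(x\to0). \tag{1.3}$$
*If $V$ and $\tilde V$ are real analytic, then $\tilde V(\tilde x_0+x)=V(x_0+Ax)$ for all $x\in\mathbb R^d$.*

No genericity or non-degeneracy is required of $\tilde V$. The condition at $x_0$ involves only a finite jet, so it also applies to polynomials.

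**Corollary 1.4.** *Let $p\ge n$ be even. For Lebesgue almost every real polynomial $V$ of degree $p$ with positive definite leading form, the following holds. Every real analytic $\tilde V$ satisfying Hypothesis 1.1(b) and (1.2) is obtained from $V$ by a translation and an element of $\mathscr G$.*

For $d=1$ and case (S), one can take $Q=V'''(x_0)$ by [CG], [He]. In general we obtain $n$ and $Q$ from Noetherian arguments and do not compute them.

The difficulty is that the normal form is not triangular in $V$. The homogeneous part $V_m$ first enters through its average over the invariant tori, and this average kills every monomial with an odd exponent. In the classical normal form, any change of these monomials can be compensated by the even ones, so the quantum corrections are indispensable. The proof uses them to all orders and has three steps.

1. We regrade the normal form, giving $\varepsilon^2$ the degree $3$ instead of $4$. In this grading the differential of the map from $V$ to its normal form has an explicit leading part. It resums the third order Moyal term used in [CG].
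2. If a potential with indeterminate Taylor coefficients has the same normal form as a second potential, then the range of the differential at the first lies in the range at the second. A dimension count shows that the two potentials must agree. Comparing tangent spaces in this way is borrowed from the theory of generic identifiability in projective geometry (Terracini's lemma, see Chiantini–Ciliberto [CC]).
3. Using that the Weyl algebra is Noetherian, we show that in high degrees the differential is injective with a bounded loss of degree. This reduces all genericity conditions to a single one.

Section 2 recalls the normal form. Section 3 carries out the three steps, and Section 4 combines them. Appendix A passes from the eigenvalues to the normal form by means of the harmonic approximation.

## 2. Notations and Preliminaries

We write $\mathbb N=\{0,1,\dots\}$. Let $\mathbb F$ be a field containing $\mathbb R$, and set
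$$\mathscr A=\mathbb F[[x,\xi,s]],\qquad x=(x_1,\dots,x_d),\quad\xi=(\xi_1,\dots,\xi_d).$$
The variable $s$ stands for $-\varepsilon^2/4$. We use two gradings, the *weight* and the *degree*:
$$\operatorname{wt}(x^\alpha\xi^\beta s^j)=|\alpha|+|\beta|+4j,\qquad \deg(x^\alpha\xi^\beta s^j)=|\alpha|+|\beta|+3j .$$
The part of weight $m$ of $a\in\mathscr A$ is denoted by $a_m$.

The Moyal bracket, which is the Weyl symbol of $i/\varepsilon$ times the commutator, is
$$\operatorname{ad}(a)b=[a,b]=\sum_{l\ge0}\frac{s^l}{(2l+1)!}\,(\partial_\xi\cdot\partial_{x'}-\partial_x\cdot\partial_{\xi'})^{2l+1}a(x,\xi)\,b(x',\xi')\Big|_{(x',\xi')=(x,\xi)}. \tag{2.1}$$
If $g$ has weight $m$, then $\operatorname{ad}g$ raises the weight by $m-2$. For a polynomial $g(x,\xi)$ and formal variables $\eta=(\eta_1,\dots,\eta_d)$,
$$[g,e^{\eta\cdot x}]=e^{\eta\cdot x}\sum_{l\geq0}s^l g^{(2l+1)}, \tag{2.2}$$
where $g^{(i)}$ is the part of $g(x,\xi+\eta)$ which is homogeneous of order $i$ in $\eta$. If $g$ is homogeneous of order $m$, then
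$$g^{(m)}=g(0,\eta),\qquad g^{(m-1)}=x\cdot\partial_xg(0,\eta)+\xi\cdot\partial_\xi g(0,\eta). \tag{2.3}$$

Set $I_j=\frac12(x_j^2+\xi_j^2)$ and $\mathscr N=\mathbb F[[I,s]]$. Let $\langle\cdot\rangle:\mathscr A\to\mathscr N$ be the average over all rotations of the planes $(x_j,\xi_j)$, extended $\mathbb F$-linearly. With $\eta^2:=(\eta_1^2,\dots,\eta_d^2)$, it is given by
$$\langle e^{\eta\cdot x+\zeta\cdot\xi}\rangle=\sum_{a\in\mathbb N^d}\frac{(\eta^2+\zeta^2)^aI^a}{2^{|a|}\,a!^2}. \tag{2.4}$$
The bracket is invariant under these rotations. It vanishes on $\mathscr N\times\mathscr N$, because the corresponding operators are diagonal in the Hermite basis. Thus
$$\langle[a,F]\rangle=0\qquad(a\in\mathscr A,\ F\in\mathscr N). \tag{2.5}$$

### The normal form

Put $B=t''(0)^{-1/2}$. Given an orthogonal matrix $O$, a diagonal matrix $\mu=\operatorname{diag}(\mu_j)$ and coefficients $v=(v_\alpha)_{|\alpha|\ge3}$, all over $\mathbb F$, we set $\omega_j=\mu_j^2$ and
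$$h=h_{O,\mu,v}=t(BO\mu\xi)+\frac12\sum_j\omega_jx_j^2+\sum_{|\alpha|\ge3}v_\alpha x^\alpha . \tag{2.6}$$
Here $t$ is identified with its Taylor series, which is even. Then $h_2=\omega\cdot I$.

At a non-degenerate well $x_0$ of $V$, choose $O\in SO(d)$ diagonalizing $B^{-1}V''(x_0)B^{-1}$, let $\mu_j=\sqrt{\omega_j}$, and put $A_0=B^{-1}O\mu^{-1}$. The Taylor series of
$$t(A_0^{-T}\xi)+V(x_0+A_0x)-\min V \tag{2.7}$$
then has the form (2.6). We call it a *symbol of the well*.

We always assume that $\omega_1,\dots,\omega_d$ are linearly independent over $\mathbb Q$. Then
$$X=\operatorname{ad}h_2=\sum_j\omega_j(\xi_j\partial_{x_j}-x_j\partial_{\xi_j})$$
is invertible on the kernel of $\langle\cdot\rangle$. Starting from $h^{[2]}=h$, define $g_m$ of weight $m$ and $h^{[m]}$, for $m\ge3$, by
$$Xg_m=h^{[m-1]}_m-\langle h^{[m-1]}_m\rangle,\qquad\langle g_m\rangle=0,\qquad h^{[m]}=e^{\operatorname{ad}g_m}h^{[m-1]}. \tag{2.8}$$
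We set
$$\mathscr U=\cdots e^{\operatorname{ad}g_4}e^{\operatorname{ad}g_3},\qquad F=\mathscr Uh\in\mathscr N,\qquad La=\langle\mathscr Ua\rangle .$$
The series $F$ is the *normal form* of $h$. Objects belonging to a second symbol $\tilde h$ carry a tilde.

If $\tilde h_i=h_i$ for all $i<m$, then (2.8) gives $\tilde g_i=g_i$ for $i<m$ and
$$\tilde F_m-F_m=\langle\tilde h_m-h_m\rangle,\qquad X(\tilde g_m-g_m)=\tilde h_m-h_m-\langle\tilde h_m-h_m\rangle. \tag{2.9}$$

Let $\Gamma$ be the group of diagonal matrices with entries $\pm1$. For $\sigma\in\Gamma$, the symbol $h\circ\sigma=h(\sigma x,\sigma\xi)$ again has the form (2.6). It has the same normal form as $h$, since $\sigma$ acts as one of the rotations above.

The only analytic input is the following statement, which is proved in Appendix A.

**Proposition 2.1.** *Let $V$ and $\tilde V$ satisfy Hypothesis 1.1(b) and (1.2), and let $V$ be non-resonant. Then $\min V=\min\tilde V$. For each well of $V$ there is a non-degenerate well of $\tilde V$ with the same frequencies and the same normal form.*

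### The generic symbol

Let $\mathscr P$ be the ring of real polynomial functions of $O\in SO(d)$, $\mu\in\mathbb R^d$ and $v$, each involving finitely many $v_\alpha$. It is an integral domain, because $SO(d)$ is a connected analytic manifold. Let $\mathbb K$ be its field of fractions. Inserting the coordinate functions into (2.6) gives a symbol over $\mathbb K$, the *generic symbol*.

For this symbol, all coefficients of $g_m$, $F$ and $L$ lie in the ring generated by $\mathscr P$ and the elements $(\omega\cdot\nu)^{-1}$, $\nu\in\mathbb Z^d\setminus\{0\}$. We call real values of $(O,\mu,v)$ *admissible* if $\mu_j>0$ and the $\omega_j$ are linearly independent over $\mathbb Q$. The construction (2.8) commutes with evaluation at admissible values.

### Transposes

Let $u=(u_1,\dots,u_d)$ and $\tau$ be new variables. We give $\eta_j$, $u_j$ and $\tau$ the degrees $1$, $2$ and $3$. We pair $\mathscr N$ with $\mathbb F[u,\tau]$ by
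$$(I^as^j\mid u^b\tau^i)=2^{|a|}a!^2\,j!\;\delta_{ab}\,\delta_{ij}.$$
This pairing is perfect in each degree. By (2.4), for an indeterminate $p$,
$$\big(s^re^{sp}\langle e^{\eta\cdot x+\zeta\cdot\xi}\rangle\,\big|\,f\big)=(\partial_\tau^rf)(\eta^2+\zeta^2,p). \tag{2.10}$$
If a linear map $\Lambda:\mathbb F[[x]]\to\mathscr N$ does not lower the degree, its transpose $\Lambda^*:\mathbb F[u,\tau]\to\mathbb F[\eta]$ is defined by $\Lambda^*f=(\Lambda e^{\eta\cdot x}\mid f)$. Thus
$$(\Lambda W\mid f)=W(\partial_\eta)\,\Lambda^*f\,\big|_{\eta=0}. \tag{2.11}$$

## 3. Variation of the normal form

The first lemma is a form of the Hellmann–Feynman formula. It identifies $L$ as the differential of $h\mapsto F$.

**Lemma 3.1.** *Let $\delta$ be a derivation of the field $\mathbb F$, acting on the coefficients of formal series. Then $\delta F=L(\delta h)$.*

*Proof.* The coefficients in (2.1) are rational, so $\delta[a,b]=[\delta a,b]+[a,\delta b]$. Hence, for $g$ of weight at least $3$,
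$$\delta\circ e^{\operatorname{ad}g}=e^{\operatorname{ad}g}\circ\delta+\operatorname{ad}(g^\sharp)\,e^{\operatorname{ad}g},\qquad g^\sharp=\sum_{i\ge0}\frac{(\operatorname{ad}g)^i\,\delta g}{(i+1)!}.$$
Each $e^{\operatorname{ad}g_m}$ preserves the bracket. Iteration therefore gives $\delta F=\mathscr U(\delta h)+[b,F]$ for some $b\in\mathscr A$. We take the average and use (2.5) and $\delta F\in\mathscr N$. ∎

The next lemma explains the choice $\deg s=3$. We introduce the cubic form $P$ and the ring homomorphism $\pi:\mathbb F[u,\tau]\to\mathbb F[\eta]$ by
$$P(\eta)=g_3(0,\eta),\qquad(\pi f)(\eta)=f(\eta^2,P(\eta)).$$

**Lemma 3.2.** (a) *On $\mathbb F[[x]]$ we have $L=\sum_{r\ge0}L_r$, where $L_r$ raises the degree by exactly $r$. Moreover $L_0^*=\pi$.*

(b) *Let $m\geq4$, let $\tilde h_i=h_i$ for $i<m$, and set $r=\lfloor m/2\rfloor-1\geq1$. Then $\tilde L_i=L_i$ for $i<r$, and*
$$(\tilde L_r-L_r)^*f=Z\cdot\partial_\eta\big(\pi\partial_\tau^rf\big)+\Psi\;\pi\partial_\tau^{r+1}f. \tag{3.1}$$
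*Here, with $b_i=(\tilde g_i-g_i)|_{s=0}$,*
$$Z(\eta)=\partial_xb_{2r+2}(0,\eta),\qquad\Psi(\eta)=b_{2r+3}(0,\eta)-Z\cdot\partial_\eta P.$$

*Proof.* (a) Let $g$ be a monomial of weight $m$ containing $s$ to the power $j$. The $l$-th term of $\operatorname{ad}g$ in (2.1) raises the degree by
$$(m-j)+3l-2(2l+1)=m-j-l-2 .$$
This term vanishes unless $2l+1\le m-4j$. So $\operatorname{ad}g$ raises the degree by at least $\lfloor m/2\rfloor-1$, and equality requires
$$j=0,\qquad l=\lfloor(m-1)/2\rfloor. \tag{3.2}$$
Thus $\mathscr U$ does not lower the degree. Its part which preserves the degree is the exponential of the term $l=1$ of $\operatorname{ad}g_3$. By (2.2) and (2.3), this part maps $e^{\eta\cdot x}$ to $e^{sP(\eta)}e^{\eta\cdot x}$. Therefore
$$L_0e^{\eta\cdot x}=K:=e^{sP(\eta)}\langle e^{\eta\cdot x}\rangle,$$
and (2.10) gives $L_0^*=\pi$.

(b) The factors of $\mathscr U$ and $\tilde{\mathscr U}$ with index below $m$ agree. Let $\mathscr U_<$ be their product. For $i\ge m$, the operators $\operatorname{ad}g_i$ and $\operatorname{ad}\tilde g_i$ raise the degree by at least $r$. They raise it by at least $r+1$ if $i\geq 2r+4$, and so does any product of two of them. Hence
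$$\tilde{\mathscr U}-\mathscr U=\operatorname{ad}(b_{2r+2}+b_{2r+3})\,\mathscr U_<$$
modulo operators which raise the degree by at least $r+1$. In particular $\tilde L_i=L_i$ for $i<r$. By (3.2), (2.2), (2.3) and $\langle\xi_je^{\eta\cdot x}\rangle=0$,
$$(\tilde L_r-L_r)e^{\eta\cdot x}=e^{sP}\big\langle\big(s^r\,x\cdot Z+s^{r+1}b_{2r+3}(0,\eta)\big)e^{\eta\cdot x}\big\rangle=s^rZ\cdot\partial_\eta K+s^{r+1}\Psi K .$$
Now (3.1) follows from (2.10). ∎

To see that $Z$ and $\Psi$ detect $\tilde h_m-h_m$, we solve the homological equation. For $\alpha\notin2\mathbb N^d$ we have $\langle x^\alpha\rangle=0$. Let $G_\alpha$ be the polynomial with $XG_\alpha=x^\alpha$ and $\langle G_\alpha\rangle=0$.

**Lemma 3.3.** *There are rational functions $\kappa_\alpha$, $\kappa_{\alpha,j}$ of $\omega$ such that*
$$G_\alpha(0,\eta)=\kappa_\alpha\eta^\alpha,\qquad\eta_j\,\partial_{x_j}G_\alpha(0,\eta)=\kappa_{\alpha,j}\,\eta^\alpha .$$
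*If $|\alpha|$ is odd, then $\kappa_\alpha\not\equiv0$. If $|\alpha|$ is even, then $\kappa_{\alpha,j}\not\equiv0$ for some $j$.*

*Proof.* Put $m=|\alpha|$ and $z=x+i\xi$. Since $Xz_j=-i\omega_jz_j$,
$$G_\alpha=\frac{i}{2^m}\sum_{\beta\le\alpha}\binom\alpha\beta\frac{z^{\alpha-\beta}\bar z^{\beta}}{\omega\cdot(\alpha-2\beta)}.$$
This gives the stated form, with
$$\kappa_\alpha=\frac{i^{m+1}}{2^m}\sum_{\beta\le\alpha}\binom\alpha\beta\frac{(-1)^{|\beta|}}{\omega\cdot(\alpha-2\beta)},\qquad\kappa_{\alpha,j}=\frac{i^{m}}{2^m}\sum_{\beta\le\alpha}\binom\alpha\beta\frac{(-1)^{|\beta|}(\alpha_j-2\beta_j)}{\omega\cdot(\alpha-2\beta)} .$$
Choose $j$ with $\alpha_j$ odd.

Suppose first that $\alpha$ has a second non-zero entry, which is always the case if $m$ is even. Let $\nu$ be obtained from $\alpha$ by replacing $\alpha_j$ with $1$. The only vectors $\alpha-2\beta$ proportional to $\nu$ are $\pm\nu$. The two corresponding summands are equal in $\kappa_\alpha$ if $m$ is odd, and in $\kappa_{\alpha,j}$ if $m$ is even. So the function in question has a pole along $\omega\cdot\nu=0$.

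In the remaining case $x^\alpha=x_j^m$ with $m$ odd, so $G_\alpha$ is an odd polynomial in $(x_j,\xi_j)$. Integrating $XG_\alpha=x_j^m$ over half a period gives $-2\omega_j\kappa_\alpha=\int_0^\pi\sin^m\theta\,d\theta\neq0$. ∎

We can now prove uniqueness for the generic symbol.

**Proposition 3.4.** *Let $h$ be the generic symbol and let $\mathbb F$ be a field containing $\mathbb K$. Let $\tilde h=h_{\tilde O,\mu,\tilde v}$ be a symbol over $\mathbb F$ with $\tilde F=F$. Then $\tilde h\circ\sigma=h$ for some $\sigma\in\Gamma$.*

*Proof.* Let $D_N=\binom{N+d}{d}$ be the dimension of the space of polynomials of degree at most $N$ in $d$ variables.

*Step 1: The ranges of $L$ and $\tilde L$.* Let $|\alpha|\ge3$. In characteristic zero, derivations extend to every field extension ([La], Ch. VIII, §5). So $\partial/\partial v_\alpha$ extends from $\mathbb K$ to a derivation $\delta$ of $\mathbb F$. By Lemma 3.1,
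$$Lx^\alpha=\delta F=\delta\tilde F=\tilde L(\delta\tilde h).$$
Since $\delta$ vanishes on $\mathbb R$, the series $\delta\tilde h$ is the sum of an element of $\mathbb F[[x]]$ and a linear combination of the $d^2$ series $\xi_j(\partial_it)(B\tilde O\mu\xi)$. Therefore $\tilde L(\mathbb F[[x]])$ has finite codimension in
$$\mathscr T=\tilde L(\mathbb F[[x]])+L(\mathbb F[x]).$$
As $\tilde L$ does not lower the degree, $\mathscr T$ has dimension at most $D_N+C$ modulo terms of degree greater than $N$, with $C$ independent of $N$. Let $\operatorname{gr}\mathscr T$ be the graded space spanned by the lowest degree parts of the elements of $\mathscr T$. We have shown that
$$\dim(\operatorname{gr}\mathscr T)_{\deg\le N}\le D_N+C. \tag{3.3}$$

*Step 2: The range of $L_0$ almost exhausts $\operatorname{gr}\mathscr T$.* By Lemma 3.3, $P=\sum_{|\alpha|=3}\kappa_\alpha v_\alpha\eta^\alpha$ contains every $\eta_j^3$. Hence $P\circ\sigma\ne P$ for $\sigma\neq1$. Expressions which are even in each $\eta_j$ can be written in terms of $u=\eta^2$. In this sense we define, for $\phi\in\mathbb F[\eta]$,
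$$R(u,\tau)=\prod_{\sigma\in\Gamma}\big(\tau-P(\sigma\eta)\big),\qquad f_\phi(u,\tau)=\sum_{\sigma\in\Gamma}\phi(\sigma\eta)\prod_{\sigma'\ne\sigma}\big(\tau-P(\sigma'\eta)\big).$$
Then
$$\pi R=0,\qquad c:=\pi\partial_\tau R=\prod_{\sigma\ne1}(P-P\circ\sigma)\ne0,\qquad\pi f_\phi=c\,\phi .$$
Since $\deg f_\phi\le\deg\phi+\deg c$, the rank of $\pi=L_0^*$ in degrees at most $N$ is at least $D_{N-\deg c}=D_N-O(N^{d-1})$.

Let $\Lambda$ be any map which raises the degree by a fixed amount and sends $\mathbb F[x]$ into $\operatorname{gr}\mathscr T$. The map $L_0$ also sends $\mathbb F[x]$ into $\operatorname{gr}\mathscr T$. By duality and (3.3), the rank of $f\mapsto(\pi f,\Lambda^*f)$ in degrees at most $N$ is at most $D_N+C$. Subtracting the rank of $\pi$, we obtain
$$\operatorname{rank}\big(\Lambda^*|_{\{f\in\ker\pi\;\mid\;\deg f\le N\}}\big)=O(N^{d-1}). \tag{3.4}$$
We shall test (3.4) on the polynomials $R^if$ with fixed $i\geq1$ and $f\in\mathbb F[u]$. They lie in $\ker\pi$, and those of degree at most $N$ form a space whose dimension grows like $N^d$.

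*Step 3: The cubic terms.* Take $\Lambda=\tilde L_0$. For $f\in\mathbb F[u]$,
$$\tilde L_0^*(Rf)=f(\eta^2)\prod_{\sigma\in\Gamma}(\tilde P-P\circ\sigma).$$
By (3.4) the product must vanish, so $\tilde P=P\circ\sigma$ for some $\sigma$. Lemma 3.3 gives $\tilde h_3=h_3\circ\sigma$. We replace $\tilde h$ by $\tilde h\circ\sigma$, to which Steps 1 and 2 also apply. Thus we may assume $\tilde h_3=h_3$.

*Step 4: The higher terms.* Suppose that $\tilde h\ne h$. Let $m\ge4$ be the first weight in which they differ, and write $\tilde h_m-h_m=U(x)+S(\xi)$. By (2.9) and $\tilde F=F$, the difference $G=\tilde g_m-g_m$ satisfies
$$\langle U+S\rangle=0,\qquad XG=U+S,\qquad\langle G\rangle=0 .$$
In particular $G$ does not depend on $s$. Let $r$, $Z$ and $\Psi$ be as in Lemma 3.2(b). We claim that $(Z,\Psi)\ne0$.

If $m$ is odd, then $S=0$ because $t$ is even. Moreover $Z=0$, and $\Psi=G(0,\eta)$ is non-zero by Lemma 3.3.

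If $m$ is even, then $Z=\partial_xG(0,\eta)$. Assume that $Z=0$. Then
$$S(\eta)=(XG)(0,\eta)=\sum_j\omega_j\eta_jZ_j(\eta)=0.$$
Hence $\langle U\rangle=0$, and by (2.4) $U$ contains no monomial with exponent in $2\mathbb N^d$. Lemma 3.3 and $Z=0$ now give $U=0$, a contradiction. This proves the claim.

By Lemma 3.2(b), the map $\Lambda=\tilde L_r-L_r$ sends $\mathbb F[x]$ into $\operatorname{gr}\mathscr T$, so (3.4) applies. If $\Psi\neq0$, then (3.1) gives
$$\Lambda^*(R^{r+1}f)=(r+1)!\,\Psi\,c^{r+1}f(\eta^2),\qquad f\in\mathbb F[u].$$
This is injective in $f$ and contradicts (3.4). If $\Psi=0$, then $Z\ne0$ and
$$\Lambda^*(R^{r}f)=r!\;Z\cdot\partial_\eta\big(c^{r}f(\eta^2)\big),\qquad f\in\mathbb F[u]. \tag{3.5}$$
Choose an index $j$ and a hyperplane $\{\eta_j=a\}$ on which $Z_j$ does not vanish identically. If a non-zero polynomial $\phi$ vanishes there to exact order $i\ge1$, then $Z\cdot\partial_\eta\phi$ vanishes to exact order $i-1$. So restriction to the hyperplane is injective on the kernel of $Z\cdot\partial_\eta$. In degrees at most $N$, this kernel therefore has dimension $O(N^{d-1})$. Hence the rank of (3.5) grows like $N^d$. Since $r\geq1$, this again contradicts (3.4). ∎

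Proposition 3.4 alone would lead to infinitely many conditions on $V$, involving its whole Taylor series. The next proposition allows us to discard all but finitely many.

**Proposition 3.5.** *There are $N_0,\ell_0\in\mathbb N$ and $q_0\in\mathscr P\setminus\{0\}$ such that the following holds at all admissible $(O,\mu,v)$ with $q_0\ne0$. If $W\in\mathbb R[[x]]$ vanishes to exact order $N\ge N_0$, then $LW$ contains a non-zero term of degree at most $N+\ell_0$.*

*Proof.* In the first three steps we work with the generic symbol over $\mathbb K$.

*Step 1: A module over the Weyl algebra.* Let $\mathscr D$ be the algebra of differential operators in $u$ with coefficients in $\mathbb K[u]$. It is right Noetherian ([Co], Ch. 8). Let $\mathscr E$ be the space of operators
$$\mathbb K[u]\to\mathbb K[\eta],\qquad f\mapsto\sum_\beta p_\beta(\eta)\,(\partial_u^\beta f)(\eta^2),$$
with finitely many non-zero polynomials $p_\beta$. Under composition, $\mathscr E$ is a right $\mathscr D$-module. It is generated by the $2^d$ monomials $\eta^\gamma$, $\gamma\in\{0,1\}^d$.

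We grade $\mathscr D$ and $\mathscr E$ by the amount, possibly negative, by which an operator raises the degree. We also allow infinite sums of homogeneous elements of $\mathscr E$ whose degrees tend to $-\infty$. For a sum, $\deg$ denotes the highest degree that occurs. The component of that degree is its *top part*.

For $f\in\mathbb K[u]$ define
$$M_jf=L^*(\tau^jf),\qquad M_{j,r}f=L_r^*(\tau^jf).$$
Then $M_j=\sum_{r\geq0}M_{j,r}$, and $M_{j,r}$ is homogeneous of degree $3j-r$. In particular $\deg M_j\le3j$.

The operator $M_{j,r}$ comes from the coefficient of $s^j$ in the part of $\mathscr U$ which raises the *weight* by $j+r$. That part is a differential operator with polynomial coefficients, built from $g_3,\dots,g_{j+r+2}$. It maps $e^{\eta\cdot x}$ to a polynomial times $e^{\eta\cdot x}$. Moreover, by (2.10),
$$\big(\langle x^a\xi^be^{\eta\cdot x}\rangle\mid f\big)=\partial_\eta^a\partial_\zeta^b\,f(\eta^2+\zeta^2)\big|_{\zeta=0}.$$
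Thus $M_{j,r}\in\mathscr E$, and $M_{j,r}$ does not depend on $v_\alpha$ if $|\alpha|>j+r+2$. With $\delta_\alpha=\partial/\partial v_\alpha$, it follows that
$$\deg\delta_\alpha M_j\le4j+2-|\alpha|. \tag{3.6}$$

Now let $\alpha\notin2\mathbb N^d$ and $|\alpha|\in\{2j+1,2j+2\}$ with $j\ge1$. By (2.8), the lowest weight part of $\delta_\alpha\mathscr U$ is $\operatorname{ad}G_\alpha$. By (2.2), (2.3) and Lemma 3.3, equality holds in (3.6), and the top part of $\delta_\alpha M_j$ is
$$\Theta_\alpha f=\begin{cases}j!\,\kappa_\alpha\,\eta^\alpha f(\eta^2),&|\alpha|=2j+1,\\[2pt] 2\,j!\,\eta^\alpha\sum_i\kappa_{\alpha,i}\,(\partial_{u_i}f)(\eta^2),&|\alpha|=2j+2.\end{cases} \tag{3.7}$$

*Step 2: Finitely many $M_j$ suffice.* Let $\mathscr M$ be the set of finite sums $\sum_iM_iC_i$ with $C_i\in\mathscr D$. The top parts of its elements span a graded submodule of $\mathscr E$. Since $\mathscr E$ is Noetherian, this submodule is generated by the top parts of finitely many $Y_1,\dots,Y_p\in\mathscr M$. Choose $J,\ell\in\mathbb N$ such that each $Y_k$ is a sum of terms $M_iC$ with $i\le J$ and $3i+\deg C\le\deg Y_k+\ell$.

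Fix $j>J+\ell$ with $2j+1\ge d$. We cancel the top part of $M_j$ by subtracting right multiples of the $Y_k$ by homogeneous operators of the appropriate degrees. The remainder lies in $\mathscr M$ and has lower degree, so we can repeat this. After finitely many steps we obtain
$$M_j=\sum_{i\le J}M_iC_i+M',\qquad C_i\in\mathscr D,\quad3i+\deg C_i\le3j+\ell,\quad\deg M'<0. \tag{3.8}$$

*Step 3: Differentiation of (3.8).* Let $\alpha$ be as in (3.7). For $i\le J$, (3.6) gives
$$\deg\big((\delta_\alpha M_i)C_i\big)\le3j+J+\ell+2-|\alpha|<4j+2-|\alpha|=\deg\Theta_\alpha .$$
Also $\deg\delta_\alpha M'<0<\deg\Theta_\alpha$. Applying $\delta_\alpha$ to (3.8) therefore yields
$$\sum_{i\le J}M_i\,(\delta_\alpha C_i)=\Theta_\alpha+\text{terms of lower degree}. \tag{3.9}$$

*Step 4: Evaluation.* There are finitely many relations (3.9). Let $q_0$ be the product of a common denominator of all coefficients of the $\delta_\alpha C_i$ with the numerators of the non-zero $\kappa_\alpha$ and $\kappa_{\alpha,i}$ in (3.7). At admissible values with $q_0\neq0$, the relations (3.9) remain valid and no $\Theta_\alpha$ vanishes. A non-zero constant vector field acts surjectively on $\mathbb R[u]$. Hence $\Theta_\alpha$ has the range $\eta^\alpha\mathbb R[\eta^2]$ in both cases of (3.7).

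Put $N_0=2j+1$ and $\ell_0=j+\ell$. We claim that for each $\beta$ with $|\beta|=N\ge N_0$ there is $f\in\mathbb R[u,\tau]$ such that
$$\deg f\le N+\ell_0,\qquad L^*f=\eta^\beta+\text{terms of lower degree}. \tag{3.10}$$
If $\beta\in2\mathbb N^d$, take $f=u^{\beta/2}$. Otherwise, since $2j+1\geq d$, there is an $\alpha$ as in (3.7) with $\beta-\alpha\in2\mathbb N^d$. Choose a homogeneous $f_0\in\mathbb R[u]$ with $\Theta_\alpha f_0=\eta^\beta$. Then $\deg f_0\le N-2j$. By (3.8) and (3.9), the polynomial $f=\sum_{i\le J}\tau^i(\delta_\alpha C_i)f_0$ satisfies (3.10).

Finally, let $w_\beta x^\beta$ be a non-zero term of $W$ with $|\beta|=N$. By (2.11) and (3.10), $(LW\mid f)=\beta!\,w_\beta\ne0$. So $LW$ contains a non-zero term of degree at most $N+\ell_0$. ∎

## 4. Proof of Theorem 1.3

The Taylor coefficients of $t(C\xi)-t(\xi)$ are polynomials in the entries of the matrix $C$. By Hilbert's basis theorem, we can fix $N_1\geq\max\{N_0,2\ell_0+4\}$ such that
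$$t(C\xi)-t(\xi)=O(|\xi|^{N_1+1})\quad\Longrightarrow\quad t(C\xi)-t(\xi)=O(|\xi|^\infty). \tag{4.1}$$
We treat the Taylor coefficients of order at most $N_1$ and those of higher order separately.

### 4.1. The coefficients of low order

Let $\mathscr S$ be the polynomial ring over $\mathbb K$ in the entries of a matrix $\tilde O$ and in variables $\tilde v_\alpha$, modulo the relation $\tilde O^T\tilde O=1$. Let $h$ be the generic symbol and $\tilde h=h_{\tilde O,\mu,\tilde v}$. The construction (2.8) divides only by elements of $\mathbb K$, so $\tilde F$ has coefficients in $\mathscr S$.

Let $\mathfrak a\subset\mathscr S$ be the ideal generated by all coefficients of $\tilde F-F$. For $\sigma\in\Gamma$, let $\mathfrak b_\sigma$ be the ideal generated by the coefficients of weight at most $N_1$ of $\tilde h\circ\sigma-h$.

Let $\mathfrak p\supset\mathfrak a$ be a prime ideal. Proposition 3.4, applied over the field of fractions of $\mathscr S/\mathfrak p$, shows that $\mathfrak p$ contains some $\mathfrak b_\sigma$. Thus the finitely generated ideal $\prod_\sigma\mathfrak b_\sigma$ lies in the radical of $\mathfrak a$. Consequently
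$$\Big(\prod_{\sigma\in\Gamma}\mathfrak b_\sigma\Big)^k\subset\mathfrak a\qquad\text{for some }k.$$
This inclusion is expressed by finitely many polynomial identities with coefficients in $\mathbb K$. Let $q_1\in\mathscr P\setminus\{0\}$ be a common denominator of these coefficients.

We can evaluate the identities at any admissible $(O,\mu,v)$ with $q_1\ne0$ and at any real $(\tilde O,\tilde v)$ with $\tilde O\in O(d)$. For such values we conclude that
$$\tilde F=F\quad\Longrightarrow\quad\text{for some }\sigma\in\Gamma,\ (\tilde h\circ\sigma)_m=h_m\text{ for all }m\le N_1. \tag{4.2}$$

### 4.2. The coefficients of high order

Let $(O,\mu,v)$ be admissible with $q_0q_1\ne0$, and let $\tilde h=h_{\tilde O,\mu,\tilde v}$ be a real symbol with $\tilde F=F$. We show that $\tilde h\circ\sigma=h$ for some $\sigma\in\Gamma$.

By (4.2), we may assume that $\tilde h$ and $h$ agree up to weight $N_1$. By (4.1), their kinetic parts then agree to all orders. Thus $W=\tilde h-h\in\mathbb R[[x]]$. Suppose that $W\ne0$, and let $N>N_1$ be its order of vanishing.

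Let $F^\lambda$ and $L^\lambda$ belong to the symbol $h+\lambda W$. Their coefficients are polynomials in $\lambda$. Lemma 3.1, with $\mathbb F=\mathbb R(\lambda)$ and $\delta=d/d\lambda$, gives
$$0=\tilde F-F=\int_0^1L^\lambda W\,d\lambda=LW+\int_0^1(L^\lambda-L)W\,d\lambda .$$
By Lemma 3.2(b), the last integral contains only terms of degree at least
$$N+\lfloor N/2\rfloor-1>N+\ell_0.$$
The same then holds for $LW$, which contradicts Proposition 3.5. Hence $W=0$.

### 4.3. Conclusion

Choose $n\ge3$ such that $q_0q_1$ involves only the $v_\alpha$ with $|\alpha|\le n$. By (2.7), the jet $(\partial^\alpha V(x_0))_{2\le|\alpha|\le n}$ is a semi-algebraic function of
$$O\in SO(d),\qquad\mu\in(0,\infty)^d,\qquad(v_\alpha)_{3\le|\alpha|\le n}.$$
This parameter space has the same dimension as the space of jets, and its subset $\{q_0q_1=0\}$ has smaller dimension. Semi-algebraic maps do not increase the dimension, and a semi-algebraic set has the same dimension as its Zariski closure ([BCR], §2.8). So the image of $\{q_0q_1=0\}$ lies in the zero set of a non-zero polynomial $Q$. Both $n$ and $Q$ depend only on $d$ and $t$.

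Now let $V$, $\tilde V$ and $x_0$ be as in the theorem. A symbol $h$ of the well $x_0$ has admissible parameters with $q_0q_1\ne0$. By Proposition 2.1, some well $\tilde x_0$ of $\tilde V$ has a symbol $\tilde h$ with the same $\mu$ and the same normal form. By Section 4.2, we have $\tilde h=h$ after replacing $\tilde O$ by some $\tilde O\sigma$.

Put $A=A_0\tilde A_0^{-1}$. In (2.7), equality of the kinetic parts means that $A\in\mathscr G$. Equality of the potential parts, together with $\min V=\min\tilde V$, is (1.3). The statement on analytic potentials follows by analytic continuation. ∎

*Proof of Corollary 1.4.* Consider the jets $(j_\alpha)_{2\le|\alpha|\le p}$ for which $Q=0$, or the Hessian is singular, or the Hessian is positive definite with rationally dependent frequencies. They form a null set. The map
$$(x_0,c,j)\mapsto c+\sum_\alpha j_\alpha\,(x-x_0)^\alpha/\alpha!$$
is a smooth map between spaces of equal dimension, so it takes null sets to null sets. Hence almost no polynomial has such a jet at a critical point.

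For $V$ with positive definite leading form, the function $b\mapsto\min_x(V(x)+b\cdot x)$ is concave, and every minimizer is a supergradient. A concave function is differentiable almost everywhere, so by Fubini's theorem almost every such $V$ has a single well. Theorem 1.3 therefore applies to almost every $V$. ∎

## Appendix A. From the eigenvalues to the normal form

We prove Proposition 2.1. For a single non-degenerate well in case (S), it is contained in [Sj] and [GPU]. We use the harmonic approximation in the following form; see the main theorem of [KR1] for case (L) and [Si] for case (S).

**Theorem A.1.** *Assume Hypothesis 1.1, and let all wells be non-degenerate. Let $e_1\le e_2\le\dots$ list, with multiplicity, the numbers $\sum_j\omega_j(\nu_j+\frac12)$, $\nu\in\mathbb N^d$, for all wells. Then for each $k$,*
$$E_k(\varepsilon)=\min V+\varepsilon e_k+o(\varepsilon).$$

For a real $a\in\mathscr A$ of weight $m$, substitute $x=\sqrt\varepsilon\,y$, $\xi=-i\sqrt\varepsilon\,\partial_y$ and $s=-\varepsilon^2/4$, using Weyl ordering. The result is $\varepsilon^{m/2}\hat a$, where $\hat a$ is a symmetric differential operator with polynomial coefficients.

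Let $x_0$ be any well, possibly degenerate, and let $A_0$ be any invertible matrix. Let $h$ be the Taylor series of (2.7). For a Schwartz function $\phi$ set
$$\phi_\varepsilon(x)=\phi\big(\varepsilon^{-1/2}A_0^{-1}(x-x_0)\big).$$
We multiply the scalar product by $\varepsilon^{d/2}/|\det A_0|$ in case (L) and by $\varepsilon^{-d/2}/|\det A_0|$ in case (S). Then the scalar product of $\phi_\varepsilon$ and $\psi_\varepsilon$ converges to that of $\phi$ and $\psi$ in $L^2(\mathbb R^d)$. Also, the norms of all translates of $\phi_\varepsilon$ are uniformly bounded.

We apply Taylor's formula to $V$ and, in case (L), to $\phi_\varepsilon(x+\varepsilon\gamma)$. By the polynomial bound on $V$ and the decay of $c_\gamma$, we obtain in norm, for every $J$,
$$(H_\varepsilon-\min V)\phi_\varepsilon=\sum_{m=2}^J\varepsilon^{m/2}(\hat h_m\phi)_\varepsilon+O(\varepsilon^{(J+1)/2}). \tag{A.1}$$

*Proof of Proposition 2.1.*

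*Step 1: The wells of $\tilde V$ are non-degenerate.* Since $T_\varepsilon\ge0$, (A.1) gives $E_1(\varepsilon)\to\min V$, and likewise for $\tilde V$. So the two minima agree. We normalize them to be $0$.

At a degenerate well of $\tilde V$, the operator $\hat h_2$ commutes with the translations in some direction. Take $k$ translates, in this direction and with disjoint supports, of a fixed non-zero $\phi\in C_0^\infty(\mathbb R^d)$. Then (A.1) and the min-max principle give $\limsup_{\varepsilon\to0}\tilde E_k(\varepsilon)/\varepsilon\le C$ with $C$ independent of $k$. This contradicts (1.2), because $E_k(\varepsilon)/\varepsilon\to e_k$ and $e_k\to\infty$.

Thus the wells of $\tilde V$ are non-degenerate, and hence finite in number. By Theorem A.1, $V$ and $\tilde V$ have the same sequence $(e_k)$. It is strictly increasing, since $V$ is non-resonant.

*Step 2: The frequencies.* Let $\omega^1,\dots,\omega^p$ be the frequency vectors of the wells of $V$, and put $\rho=(\frac12,\dots,\frac12)$. Set $\Sigma_i=\{\omega^i\cdot(\nu+\rho)\mid\nu\in\mathbb N^d\}$, and let $\Omega_i$ be the $\mathbb Q$-span of the entries of $\omega^i$. By non-resonance, $\Sigma_{i'}\cap\Omega_i=\emptyset$ for $i'\ne i$.

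Let $\tilde\omega$ belong to a well of $\tilde V$. The sets $\{\nu\in\mathbb Q^d\mid\tilde\omega\cdot(\nu+\rho)\in\Omega_i\}$ are finitely many affine subspaces which cover $\mathbb N^d$. One of them must be all of $\mathbb Q^d$. So all levels of this well lie in a single $\Sigma_i$.

Fix $i$, and consider the well of $\tilde V$ which produces the level $\min\Sigma_i$. This is then its lowest level, so $\tilde\omega\cdot\rho=\omega^i\cdot\rho$. Since $\tilde\omega\cdot\rho+\tilde\omega_j\in\Sigma_i$, we have $\tilde\omega_j=\omega^i\cdot\nu^j$ with $\nu^j\in\mathbb N^d\setminus\{0\}$. Summing over $j$ gives $\sum_j\nu^j=(1,\dots,1)$. Hence the $\nu^j$ are the unit vectors, and $\tilde\omega=\omega^i$ after reordering.

*Step 3: The normal form.* Let $h$ be a symbol of a well of $V$. Under the substitution above, $e^{\operatorname{ad}g_m}$ becomes conjugation by $\exp(i\varepsilon^{m/2-1}\hat g_m)$. So there is an operator valued formal series $\mathscr V=1+O(\sqrt\varepsilon)$ with
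$$\sum_m\varepsilon^{m/2}\hat h_m=\mathscr V^{-1}\Big(\sum_m\varepsilon^{m/2}\hat F_m\Big)\mathscr V .$$
Each $\hat F_m$ commutes with all $\hat I_j$. Hence the Hermite functions satisfy $\hat F_m\psi_\nu=\lambda_m(\nu)\psi_\nu$ with real $\lambda_m(\nu)$, and $\lambda_2(\nu)=\omega\cdot(\nu+\rho)$.

The coefficients of $\mathscr V^{-1}\psi_\nu$ are Schwartz functions. We truncate this series and use (A.1). This shows that $\sum_{m\le J}\varepsilon^{m/2}\lambda_m(\nu)$ lies within $O(\varepsilon^{(J+1)/2})$ of the spectrum of $H_\varepsilon$.

Let $k$ be the index with $e_k=\lambda_2(\nu)$. By Theorem A.1, for small $c>0$ and small $\varepsilon$, the only point of the spectrum within $c\varepsilon$ of $\varepsilon e_k$ is $E_k(\varepsilon)$. Therefore
$$E_k(\varepsilon)\sim\sum_{m\ge2}\varepsilon^{m/2}\lambda_m(\nu).$$
The same argument applies, with the same $k$, to the well of $\tilde V$ found in Step 2. By (1.2), $\tilde\lambda_m(\nu)=\lambda_m(\nu)$ for all $m$ and $\nu$. So the differential operator with Weyl symbol $\tilde F_m-F_m$ annihilates every Hermite function. Hence it is zero, and $\tilde F=F$. ∎
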